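\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title{Almost exponential lower bounds for variable elimination\\ and uniform approximation in $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimizing a sum of squares of linear forms over all but $n$ variables leaves a sum of $n$ squares. We show that for $p$th powers, with $1<p<\infty$ and $p\neq2$, describing the result can require $\exp(n^{c/\log\log n})$ terms, or bits, even when any fixed multiplicative error is allowed. The same lower bound holds for the uniformity function of the uniform approximation property of $L_p$, whose growth Bourgain placed between superpolynomial and exponential in 1992. At relative error of order $1/n$, it also holds for the reduction of power-law resistor networks with $n$ terminals. All three bounds come from one explicit construction: a matrix of very low rank that is close to the identity in the norm of factorization through $\ell_p$.
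\end{abstract}

\section{Introduction}

Eliminating variables from a quadratic energy is inexpensive. However many variables are removed, the Schur complement on the remaining $n$ is a sum of $n$ squares. For an exponent $1<p<\infty$, elimination produces a function of the form
\begin{equation}\label{eq:energy}
F(\xi)=\min_{z}\|L\xi+Hz\|_p,\qquad \xi\in\R^n,
\end{equation}
where $L$ and $H$ are real matrices with $N$ rows. We call $F$ a \textit{reduced energy with $N$ terms}. Such functions describe the terminal behaviour of power-law networks, and those that are norms are exactly the norms of quotients of subspaces of $\ell_p^N$. When nothing is eliminated, polynomially many terms suffice to approximate $F$ within any fixed factor \citep{BLM89}. The question is how many are needed in general.

A closely related question goes back to \citet{PR75}. Let $k_p(n,K)$ be the least $N$ such that every subspace of $L_p$ of dimension at most $n$ is fixed pointwise by an operator on $L_p$ of norm at most $K$ and rank at most $N$. This is the \textit{uniformity function} of the uniform approximation property, and it equals $n$ when $p=2$. For the other exponents $1<p<\infty$, \citet{Bou92} proved an exponential upper bound and showed that there is no polynomial one. He left the true growth open, even for translation-invariant subspaces. We know of no earlier lower bound beyond the quasi-polynomial range $\exp((\log n)^{O(1)})$.

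A small example shows the mechanism that we exploit. Take $p$ large, and index the characters of a finite group by the $2\times2$ matrices over a large finite field. Matrices of rank one are rare, but they are so evenly spread that a bounded Fourier multiplier on $L_p$ that equals one on them must be close to one on average. The conclusion extends to $2\times M$ matrices with no loss depending on $M$, because each of them lies in a linear copy of the $2\times2$ space. A $2\times M$ matrix of rank one is described by $M+2$ parameters and is linear in $M$ of them, so the argument can be applied again to those $M$. Each repetition halves the dimension and uses only two field elements.

Our contribution is to carry out this iteration for every $p\neq2$. It yields a decomposition $I=A+B$ of a very large identity matrix in which $A$ has rank at most $n$ and $B$ factors through $\ell_p$ with small norm. The main theorem draws two conclusions from it. For every fixed $K$ and all large $n$, some reduced energy on $\R^n$ needs $\exp(n^{c/\log\log n})$ terms to be approximated within the factor $K$, and
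\[
k_p(n,K)\ge\exp\big(n^{c/\log\log n}\big),
\]
where $c>0$ depends only on $p$. The second bound is attained on a span of Walsh functions. Together with Bourgain's upper bound, it rules out quasi-polynomial growth and determines $\log\log k_p(n,K)$ up to a factor $O(\log\log n)$. We do not remove that factor, so whether $k_p(n,K)\ge\exp(n^c)$ remains open.

The paper draws on several lines of work. \citet{FJS88} obtained a stretched exponential lower bound for the uniformity function of $L_1$, and \citet{JP91} showed that linear growth characterizes weak Hilbert spaces. Testing an operator against a small trace functional is the method of \citet{Enf73} and \citet{Dav73}, and the gain from small Fourier coefficients in $\ell_p$ appears in Davie's argument. The use of Walsh subspaces for the present problem is due to \citet{Bou92}. Our distribution on characters is a small-bias distribution in the sense of \citet{NN93}, although we need a much stronger property than small bias. We establish it by a hybrid argument, as in the theory of pseudorandom generators \citep{Yao82}. Chains of local estimates for multipliers also underlie the work of \citet{LS11}. \citet{Pis15} showed that general $n$-dimensional normed spaces form a doubly exponentially large family, and we prove a nearly as strong statement within the quotients of subspaces of $\ell_p$. For networks, \citet{KPRS23} showed that three-terminal gas networks have no exact reductions of bounded size. \citet{Che26} extended this to all $p\neq2$ and proved that relative error $\varepsilon$ can require order $\varepsilon^{-1/3}/\log(1/\varepsilon)$ edges. Our network bound concerns growth in the number of terminals.

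Section~\ref{sec:main} constructs the decomposition and proves the main theorem. Section~\ref{sec:large} gives a closed form for large exponents, Section~\ref{sec:networks} treats networks, and Section~\ref{sec:conclusion} concludes. A counting lemma is proved in Appendix~A.

\section{A low-rank approximation of the identity}\label{sec:main}

\subsection{Set-up and notation}

Scalars are real and logarithms are natural. Fix $1<p<\infty$ with $p\neq2$, let $p'$ be the conjugate exponent, and put
\[
p_*=\max(p,p'),\qquad r=\Big\lceil\frac{p_*+2}{p_*-2}\Big\rceil\ge2,\qquad s=r+1,\qquad c_0=\frac{1}{6r^2s}.
\]
The choice of $r$ ensures that
\begin{equation}\label{eq:r}
p_*r-2s\ge p_*.
\end{equation}
A function $\widetilde F$ is a \textit{$K$-approximation} of $F$ if $F\le\widetilde F\le KF$ everywhere.

For a square matrix $B$ indexed by a finite set, define
\[
\gamma_p(B)=\inf\ \max_x\|e(x)\|_p\,\max_y\|j(y)\|_{p'},
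\]
where the infimum runs over all finite sets $\Omega$ and all vectors $e(x),j(y)\in\R^\Omega$ with $B(x,y)=\langle e(x),j(y)\rangle$. This functional is homogeneous and subadditive. Indeed, a factorization of cost $t$ can be rescaled so that the two maxima are $t^{1/p}$ and $t^{1/p'}$, and concatenating two such factorizations costs at most the sum of their costs. Exchanging $e$ and $j$ shows that $\gamma_p(B)=\gamma_{p'}(B)$ when $B$ is symmetric.

Let $\F$ be a field whose order $q$ is a power of two, and let $\psi:\F\to\{-1,1\}$ be a nontrivial additive character. The characters of $\F^d$ are $\chi_\lambda(x)=\psi(\lambda\cdot x)$, $\lambda\in\F^d$. Matrices over $\F$ are treated as vectors, with the entrywise dot product. To a random vector $Z\in\F^d$ we attach the real matrix
\[
A_Z(x,y)=\E\,\chi_Z(x)\chi_Z(y)=\E\,\chi_Z(x-y),\qquad x,y\in\F^d.
\]
It is symmetric, has un<br>it diagonal, and equals $I$ when $Z$ is uniform. We compare the laws of two random vectors through the distance
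\[
\Delta(Z,Z')=\gamma_p(A_Z-A_{Z'}).
\]

\subsection{Two ways to bound the distance}

We use one bound based on coupling and one based on Fourier coefficients. The Fourier bound is useful only in low dimension, and part (c) below transports it to any dimension.

\begin{lemma}\label{lem:tools}
Let $Z$ and $Z'$ be random vectors in $\F^d$.
(a) Under any coupling, $\Delta(Z,Z')\le2P(Z\neq Z')$.
(b) If $b(x)=\E\chi_Z(x)-\E\chi_{Z'}(x)$, then $\Delta(Z,Z')\le\big(\sum_x|b(x)|^{p_*}\big)^{1/p_*}$.
(c) If $R:\F^d\to\F^{d'}$ is a random linear map independent of $Z$ and $Z'$, then $\Delta(RZ,RZ')\le\Delta(Z,Z')$.
\end{lemma}

\noindent\textbf{Proof:} Each matrix $(\chi_\lambda(x)\chi_\lambda(y))_{x,y}$ has $\gamma_p\le1$, so (a) follows by convexity. For (b), write $b(x-y)=\langle e(x),j(y)\rangle$, where $e(x)=(b(x-\omega))_{\omega\in\F^d}$ and $j(y)$ is the unit vector at $y$. This gives the stated bound for $\gamma_{p_*}$, which equals $\gamma_p$ on symmetric matrices. For (c), a fixed $R$ satisfies $A_{RZ}(x,y)=A_Z(R^\top x,R^\top y)$, and likewise for $Z'$. Composing a factorization with $R^\top$ does not increase its cost. Averaging over $R$ completes the proof.\hfill$\square$

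\medskip
The next lemma allows a uniform matrix with $s$ rows to be replaced by one of rank at most $s-1$. The error does not depend on the number of columns.

\begin{lemma}\label{lem:step}
Let $M\ge1$, and let $U\in\F^{s\times r}$, $Y\in\F^{r\times M}$ and $Z\in\F^{s\times M}$ be independent and uniform. Then $\Delta(UY,Z)\le10/q$.
\end{lemma}

\noindent\textbf{Proof:} Introduce further independent uniform matrices $V\in\F^{r\times s}$ and $W\in\F^{s\times s}$. Let $X\in\F^{s\times s}$ have rank $\rho$. Since $(UV)\cdot X=V\cdot(U^\top X)$, averaging over $V$ gives
\[
\E\chi_{UV}(X)=P(U^\top X=0)=q^{-r\rho}.
\]
There are at most $q^{2s\rho}$ such matrices $X$, because each is the product of an $s\times\rho$ and a $\rho\times s$ matrix. Moreover, $\E\chi_W(X)$ equals one at $X=0$ and zero elsewhere. Lemma~\ref{lem:tools}(b) and \eqref{eq:r} therefore yield
\begin{equation}\label{eq:local}
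\Delta(UV,W)^{p_*}\le\sum_{\rho\ge1}q^{(2s-p_*r)\rho}\le2q^{-p_*}.
\end{equation}
Right multiplication by $Z$ is a random linear map independent of $(U,V,W)$, so $\Delta(UVZ,WZ)\le2/q$ by Lemma~\ref{lem:tools}(c).

Exposing the rows one at a time shows that each of $V$ and $W$ fails to have full row rank with probability at most $\sum_{i\ge1}q^{-i}\le2/q$. Given an invertible $W$, the matrix $WZ$ is uniform. Given a $V$ of full row rank, the matrix $VZ$ is uniform and independent of $U$. Lemma~\ref{lem:tools}(a) thus bounds each of $\Delta(WZ,Z)$ and $\Delta(UY,UVZ)$ by $4/q$. The three errors add up to $10/q$.\hfill$\square$

\begin{remark}
\textnormal{This is where $p\neq2$ matters. The exponent $2s-p_*r$ in \eqref{eq:local} can be negative with $s>r$ only if $p_*>2$.}
\end{remark}

\subsection{The construction}

Fix a number of stages $\ell\ge1$, and make all the following draws independently.

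\begin{description}
\item[\normalfont\textsc{Step 1.}] Put $d_0=2rs$ and draw $Z_0$ uniformly from $\F^{d_0}$.
\item[\normalfont\textsc{Step 2.}] For $i=1,\ldots,\ell$, put $M_i=\lfloor d_{i-1}/r\rfloor$ and arrange the first $rM_i$ entries of $Z_{i-1}$ in an $r\times M_i$ matrix $Y_i$. Draw $U_i$ uniformly from $\F^{s\times r}$ and set $Z_i=U_iY_i$, regarded as a vector of length $d_i=sM_i$.
\item[\normalfont\textsc{Step 3.}] Let $\nu$ be the law of $Z_\ell$, let $\Lambda$ be its support, and put $A=A_{Z_\ell}$.
\end{description}

\begin{proposition}\label{prop:construction}
The construction satisfies
\[
d_\ell\ge rs\,2^{\ell/r},\qquad|\Lambda|\le q^{rs(\ell+2)},\qquad\gamma_p(I-A)\le10\ell/q.
\]
\end{proposition}

\noindent\textbf{Proof:} From $d_i\ge s(d_{i-1}/r-1)$ we obtain $d_i-rs\ge(1+1/r)(d_{i-1}-rs)$. The first bound follows because $(1+1/r)^r\ge2$. The second holds because $rs(\ell+2)$ field elements are drawn in total.

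For the third, let $\delta_i$ be the distance from $Z_i$ to a uniform vector, so that $\delta_0=0$. The passage from $Z_{i-1}$ to $Z_i$ is a random linear map independent of $Z_{i-1}$, and it sends a uniform vector to $U_iY$ with $Y$ uniform. Hence $\Delta(Z_i,U_iY)\le\delta_{i-1}$ by Lemma~\ref{lem:tools}(c), and $\delta_i\le\delta_{i-1}+10/q$ by Lemma~\ref{lem:step}.\hfill$\square$

\medskip
For fixed $q$, the rank of $A$ is at most exponential in $\ell$, while its order $q^{d_\ell}$ is doubly exponential. We now choose $q$ and $\ell$ in terms of the dimension and the permitted distortion.

\begin{assumption}\label{ass:range}
The integer $n$ and the number $K\ge1$ are such that $Q=K\log n$ satisfies $160\le Q\le n^{c_0}$.
\end{assumption}

For fixed $K$, this holds whenever $n$ is large. Our lower bounds are expressed through
\begin{equation}\label{eq:Phi}
\Phi=\Phi(n,K)=Q^{\,n^{c_0/\log Q}}.
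\end{equation}
Assumption~\ref{ass:range} implies $\Phi\ge Q^2\ge160K$. For fixed $K$ and any $c<c_0$, we have $\Phi\ge\exp(n^{c/\log\log n})$ for all large $n$.

\begin{corollary}\label{cor:certificate}
Under Assumption~\ref{ass:range}, there are a group $G=\F^d$ of order $m\ge\Phi^6$, a probability vector $(\nu_\lambda)_{\lambda\in\Lambda}$ on a set $\Lambda\subset G$ with $|\Lambda|\le n$, and vectors $e(x),j(y)\in\R^\Omega$ such that
\begin{equation}\label{eq:certificate}
\sum_{\lambda\in\Lambda}\nu_\lambda\chi_\lambda(x)\chi_\lambda(y)+\langle e(x),j(y)\rangle=\mathbf 1\{x=y\},\qquad\|e(x)\|_p\le\frac1{8K},\qquad\|j(y)\|_{p'}\le1
\end{equation}
for all $x,y\in G$.
\end{corollary}

\noindent\textbf{Proof:} Choose a power of two $q$ with $80Q\le q<160Q$, so that $q\le Q^2$, and let
\[
\ell=\Big\lfloor\frac{\log n}{rs\log q}\Big\rfloor-2.
\]
Put $t=\log n/\log Q$. Since $t\ge1/c_0\ge12rs$, we have $\ell\ge t/(2rs)-3\ge t/(4rs)\ge3$. Proposition~\ref{prop:construction} gives $|\Lambda|\le n$ and
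\[
d=d_\ell\ge rs\,2^{t/(4r^2s)}\ge6\exp(c_0t)=6n^{c_0/\log Q}.
\]
Thus $m=q^d\ge\Phi^6$. Finally, $\ell<\log n$, so $\gamma_p(I-A)<1/(8K)$. A suitably scaled factorization of $I-A$ gives \eqref{eq:certificate}.\hfill$\square$

\subsection{The main result}

To pass from many distinct energies to one with many terms, we use the following elementary count, which allows arbitrary real coefficients.

\begin{lemma}\label{lem:count}
Let $D\ge\max(2,n)$, and fix finitely many test vectors in $\R^n$. The reduced energies that have at most $D$ terms and are at most $D$ on every test can be divided into at most $2^{18D^3}$ classes, in such a way that two members of a class differ by at most $1/D$ on every test.
\end{lemma}

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, $p\neq2$, and let Assumption~\ref{ass:range} hold.
(a) There is a norm on $\R^n$ of the form \eqref{eq:energy} such that every $K$-approximation of the same form has at least $\Phi$ terms. Moreover, any fixed-length binary encoding of these norms that determines a $K$-approximation of each has length at least $\Phi$.
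(b) $k_p(n,K)\ge\Phi$.
\end{theorem}

\noindent\textbf{Proof:} We use the objects of Corollary~\ref{cor:certificate}.

(a) Label $|\Lambda|$ of the coordinates of $\R^n$ by $\Lambda$. For $y\in G$, let $\xi^y$ have the entries $\chi_\lambda(y)$ in those coordinates and zeros elsewhere. Put $\theta=1/(8Kn)$ and, for each $S\subset G$, define
\[
F_S(\xi)^p=\theta^p\|\xi\|_p^p+\min_{z\in\R^S}\bigg\{\sum_{\lambda\in\Lambda}\nu_\lambda\Big|\xi_\lambda-\sum_{x\in S}z_x\chi_\lambda(x)\Big|^p+\Big\|\sum_{x\in S}z_xe(x)\Big\|_p^p\bigg\}.
\]
Each $F_S$ is a norm of the form \eqref{eq:energy}. Taking $z=0$ gives $F_S(\xi^y)\le2$ for every $y$. If $y\in S$, taking $z$ to be the unit vector at $y$ gives $F_S(\xi^y)\le1/(4K)$. If $y\notin S$, then \eqref{eq:certificate} implies that, for every $z\in\R^S$,
\[
\sum_{\lambda}\nu_\lambda\chi_\lambda(y)\Big(\chi_\lambda(y)-\sum_{x\in S}z_x\chi_\lambda(x)\Big)-\Big\langle\sum_{x\in S}z_xe(x),\,j(y)\Big\rangle=1.
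\]
H\"older's inequality then gives $F_S(\xi^y)\ge2^{-1/p'}\ge1/2$.

Consequently, every $K$-approximation $\widetilde F$ of $F_S$ satisfies
\begin{equation}\label{eq:separation}
\widetilde F(\xi^y)\le\tfrac14\quad(y\in S),\qquad\tfrac12\le\widetilde F(\xi^y)\le2K\quad(y\notin S).
\end{equation}
It therefore determines $S$, and an encoding needs at least $m\ge\Phi$ bits.

A norm of the form \eqref{eq:energy} has at least $n$ terms, since $L$ must be injective. This proves the claim about terms when $\Phi\le n$. Suppose that $\Phi>n$ and that every $F_S$ has a $K$-approximation with fewer than $\Phi$ terms. Apply Lemma~\ref{lem:count} with $D=\Phi$ and the tests $\xi^y$. By \eqref{eq:separation}, the $2^m$ approximations lie in different classes. Hence $\Phi^6\le m\le18\Phi^3$, contradicting $\Phi\ge160$.

(b) Let $E\subset\ell_p(G)$ be the span of $\{\chi_\lambda:\lambda\in\Lambda\}$, so that $\dim E\le n$. Let $T$ be an operator on $\ell_p(G)$ that fixes $E$ pointwise and has norm at most $K$. Write \eqref{eq:certificate} as $A+B=I$. The columns of $A$ belong to $E$, so $\tr(TA)=\tr A=m$.

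For $\omega\in\Omega$, let $e_\omega$ and $j_\omega$ be the coordinate functions of $e$ and $j$, regarded as vectors indexed by $G$. Then $B=\sum_\omega e_\omega j_\omega^\top$, and
\[
|\tr(TB)|=\Big|\sum_\omega\langle Te_\omega,j_\omega\rangle\Big|
\le K\Big(\sum_\omega\|e_\omega\|_p^p\Big)^{1/p}\Big(\sum_\omega\|j_\omega\|_{p'}^{p'}\Big)^{1/p'}
\le K\,\frac{m^{1/p}}{8K}\,m^{1/p'}=\frac m8.
\]
Thus $\tr T\ge7m/8$. The operator $T$ has at most $\rank T$ nonzero eigenvalues, counted with multiplicity, and each has modulus at most $K$. It follows that $\rank T\ge7m/(8K)\ge\Phi$.

Finally, identify $\ell_p(G)$ isometrically with the functions in $L_p[0,1]$ that are constant on the $m$ dyadic intervals of length $1/m$. Restricting an operator on $L_p$ to this subspace and composing it with the conditional expectation increases neither its norm nor its rank, and preserves the property of fixing $E$. The bound therefore holds in $L_p$.\hfill$\square$

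\begin{remark}
\textnormal{The additive group $G$ is a power of the two-element group. Hence $E$ may be taken to be a span of Walsh functions, and part (b) applies to the translation-invariant setting singled out by \citet{Bou92}. The last step of the proof also works in any Banach space containing uniformly isomorphic, uniformly complemented copies of $\ell_p^m$, such as the Schatten class $S_p$, after $K$ is multiplied by a constant.}
\end{remark}

\begin{remark}
\textnormal{For fixed $K>1$, exponentially many terms suffice in part (a). Keep only the span of the minimizers $z$ associated with a sufficiently fine net of the unit sphere of $F$. The vectors $L\xi+Hz$ then range over a space of dimension $\exp(O(n))$, to which the embedding theorem of \citet{BLM89} applies.}
\end{remark}

\section{The case of a large exponent}\label{sec:large}

When $p_*\ge8$, the construction has a closed form. With $r=1$ and $s=2$, the sum in \eqref{eq:local} is at most $2q^{-p_*/2}$, so the proof of Lemma~\ref{lem:step} gives the error $10/\sqrt q$. Starting from a uniform scalar $z_0$ and using independent uniform vectors $u_i\in\F^2$, we obtain
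\[
Z_\ell=z_0\,u_\ell\otimes\cdots\otimes u_1\in\F^{2^\ell},\qquad|\Lambda|\le q^{2\ell+1},\qquad\gamma_p(I-A)\le10\ell/\sqrt q.
\]
If $\sqrt q>80K\ell$, the trace argument shows that an operator of norm at most $K$ that fixes the characters of the decomposable tensors has rank at least $7q^{2^\ell}/(8K)$.

This case also explains the factor $\log\log n$. The errors of the $\ell$ stages add up, so the field must grow with $\ell$. As a result, $\log n$ is of order $\ell\log\ell$, while $\log\log m$ is of order $\ell$.

\section{Application: power-law networks}\label{sec:networks}

A \textit{network} is a finite undirected graph with positive edge weights $c_{vw}$ and a set of terminals. For terminal voltages $\xi$, its \textit{response} is
\[
F(\xi)=\min_u\Big(\sum_{vw}c_{vw}|u(v)-u(w)|^p\Big)^{1/p},
\]
where $u$ extends $\xi$ to all vertices. This is a reduced energy with one term per edge. For $p=2$, a network with $k$ terminals has an exact equivalent with at most $k(k-1)/2$ edges. The energies in Theorem~\ref{thm:main} need not be network responses, but \eqref{eq:certificate} can also be built into a graph, with a smaller gap.

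\begin{theorem}\label{thm:network}
Let $1<p<\infty$, $p\neq2$. There is $c>0$ such that, for all large $k$, some network with at most $k$ terminals has the following property. Every network on the same terminals whose response is a $(1+c/k)$-approximation has at least $\exp(k^{c/\log\log k})$ edges.
\end{theorem}

\noindent\textbf{Proof:} Apply Corollary~\ref{cor:certificate} with $n=\lfloor k/2\rfloor$ and $K=p$. The terminals are the pairs $(\lambda,\pm)$ with $\lambda\in\Lambda$, and the test $\xi^y$ gives them the voltages $\pm\chi_\lambda(y)$. Set $\tau=\beta/n$, where $\beta\in(0,1]$ will depend only on $p$, and define $\kappa>0$ by $\kappa^{-p'}=\tau/(8p)$.

\textit{The network.} Fix a nonempty $S\subset G$, and consider the vectors $a_\lambda=(\chi_\lambda(x))_{x\in S}$ and $f_\omega=(e_\omega(x))_{x\in S}$ in $\R^S$. By \eqref{eq:certificate},
\begin{equation}\label{eq:balance}
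\sum_\lambda\nu_\lambda\chi_\lambda(y)a_\lambda+\sum_\omega j_\omega(y)f_\omega=0\qquad(y\notin S).
\end{equation}
For a small $h>0$, let
\[
\zeta=\sum_\lambda w_\lambda a_\lambda+h\sum_\omega\sigma_\omega f_\omega,\qquad v=[\zeta+\eta].
\]
Here the $w_\lambda$ are uniform on $[-1,1]$, the $\sigma_\omega$ are uniform on $[0,1]$, $\eta$ has a smooth density supported in $[-h,h]^S$, and all these variables are independent. The brackets denote rounding down to the lattice $h^2\mathbb Z^S$. Write $v_\lambda^\pm$ for $v$ with $w_\lambda$ replaced by $\pm1$, and $v_\omega^0,v_\omega^1$ for $v$ with $\sigma_\omega$ replaced by $0,1$. These random lattice points take finitely many values, which form the internal vertices. The edges and their weights are specified by the energy
\[
\mathcal E(u)=\frac12\sum_{\lambda,\pm}\nu_\lambda\,\E\big|\xi_{\lambda,\pm}-u(v_\lambda^\pm)\big|^p
+\Big(\frac\kappa h\Big)^p\sum_\omega\E\big|u(v_\omega^1)-u(v_\omega^0)\big|^p.
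\]
Denote the response of this network by $F_S$.

\textit{Tests outside $S$.} Take any voltages $u$ on the internal vertices and extend them by zero to the lattice. The function $g(z)=\E u([z+\eta])$ is smooth. With $b=\E\nabla g(\zeta)$, the fundamental theorem of calculus in $w_\lambda$ and in $\sigma_\omega$ gives
\[
\tfrac12\E\big[u(v_\lambda^+)-u(v_\lambda^-)\big]=\langle b,a_\lambda\rangle,\qquad
\tfrac1h\E\big[u(v_\omega^1)-u(v_\omega^0)\big]=\langle b,f_\omega\rangle.
\]
For $y\notin S$, taking the inner product of \eqref{eq:balance} with $b$ therefore yields
\[
\frac12\sum_{\lambda,\pm}\nu_\lambda\,\xi^y_{\lambda,\pm}\,\E\big[\xi^y_{\lambda,\pm}-u(v_\lambda^\pm)\big]
-\frac1h\sum_\omega j_\omega(y)\,\E\big[u(v_\omega^1)-u(v_\omega^0)\big]=1.
\]
By H\"older's inequality, $1\le\mathcal E(u)^{1/p}(1+\kappa^{-p'})^{1/p'}$. Hence
\begin{equation}\label{eq:out}
F_S(\xi^y)\ge1-\frac\tau{8p}\qquad(y\notin S).
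\end{equation}

\textit{Tests in $S$.} For $y\in S$, take $u(v)=\tau v_y$, where $v_y$ is the $y$th coordinate of $v$. Rounding changes $v_y$ by at most $h^2$. Using the symmetry of the $w_\lambda$, we obtain
\[
\lim_{h\to0}\mathcal E(u)=\E|1-\tau+\tau R|^p+\kappa^p\tau^p\|e(y)\|_p^p,
\]
where $R$ is a sum of $|\Lambda|-1$ independent uniform variables on $[-1,1]$. For all real $t$,
\[
|1+t|^p\le1+pt+C_p\big(t^2+|t|^{\max(p,2)}\big).
\]
Since $\E R=0$ and $\tau^2n\le1$, Khintchine's inequality gives $\E|1-\tau+\tau R|^p\le1-p\tau+C_p'\tau^2n$. This is at most $1-\tau$ if we take $\beta=\min(1,(p-1)/C_p')$. Moreover, $\kappa^p=(8p/\tau)^{p-1}$ and $\|e(y)\|_p\le1/(8p)$, so the second term of the limit is at most $\tau/(8p)$. For sufficiently small $h$, we thus have $\mathcal E(u)\le1-\tau/2$ for each of the finitely many $y\in S$, and
\begin{equation}\label{eq:in}
F_S(\xi^y)\le1-\frac\tau{2p}\qquad(y\in S).
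\end{equation}

\textit{Counting.} By \eqref{eq:out} and \eqref{eq:in}, any $(1+\tau/(8p))$-approximations of two different $F_S$ differ by at least $\tau/(4p)$ on some test. They are at most two on every test, because $u=0$ gives $F_S(\xi^y)\le1$. Put $D=\Phi(n,p)$. For large $k$, we have $D\ge k$ and $1/D<\tau/(4p)$. If every $F_S$ had such an approximation with at most $D$ edges, Lemma~\ref{lem:count} would give $2^m-1\le2^{18D^3}$, contradicting $m\ge D^6$. The theorem follows from \eqref{eq:Phi} on taking $c$ small enough.\hfill$\square$

\section{Conclusion}\label{sec:conclusion}

For every $1<p<\infty$ other than two, a matrix of rank $n$ can approximate an identity matrix of order $\exp(n^{c/\log\log n})$ to any fixed accuracy in $\gamma_p$. This gives almost exponential lower bounds for variable elimination, for the uniformity function of $L_p$, and for the reduction of power-law networks. For the first two problems the known upper bound is $\exp(O(n))$, and closing the remaining gap is open.

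\section*{Appendix A: Proof of the counting lemma}

\noindent\textbf{Proof of Lemma~\ref{lem:count}:} Restrict all energies to the span of the tests, which we may assume to be nonzero. Among the tests, choose a basis of this span with maximal volume. By Cramer's rule, every test has coordinates in $[-1,1]$ in that basis. We may therefore assume that the tests lie in $[-1,1]^n$ and include the unit vectors. After adding zero rows, every energy has $N=\lfloor D\rfloor$ terms.

Given $F$ as in \eqref{eq:energy}, let $\Pi$ be the orthogonal projection onto the range of $H$, and replace $L$ by $(I-\Pi)L$. Then $F(\xi)=\min_{z\in\R^N}\|L\xi+\Pi z\|_p$, and a minimizer can be chosen in the range of $\Pi$. At a test, such a minimizer satisfies
\[
\|L\xi\|_2^2+\|z\|_2^2=\|L\xi+z\|_2^2\le NF(\xi)^2\le D^3.
\]
It follows that all entries of $L$ and $\Pi$ are bounded in absolute value by $D^{3/2}$, and that on the tests the minimum may be restricted to $\|z\|_\infty\le D^{3/2}$.

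Divide $[-D^{3/2},D^{3/2}]$ into at most $D^9$ intervals of length at most $D^{-6}$, and classify the pairs $(L,\Pi)$ by the intervals containing their entries. There are at most $2D^2$ entries, and hence at most $D^{18D^2}\le2^{18D^3}$ classes. For two pairs in the same class, a test $\xi$ and $\|z\|_\infty\le D^{3/2}$, the vectors $L\xi+\Pi z$ differ in $\ell_p$ norm by at most
\[
ND^{-6}\big(n+ND^{3/2}\big)\le2D^{-5/2}\le1/D.
\]
Minimizing over these $z$ proves the claim.\hfill$\square$

\end{document}
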